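\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\threed}{{\mathbb R}^3}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\eqdef}{\overset{\mbox{\tiny{def}}}{=}}
\newcommand{\av}[1]{\big\langle\!\big\langle #1 \big\rangle\!\big\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Krieger--Strain equation beyond $\alpha=1$]{Global solutions without symmetry to the Krieger--Strain equation beyond the mass conserving case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\setcounter{tocdepth}{1}

\begin{abstract}
We show that the non-local diffusion equation
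$$
\partial_t u = \left\{(-\triangle)^{-1}u\right\}\triangle u+\alpha u^2,\quad x\in\threed,
$$
has a unique global classical solution for every $\alpha\in[0,13/5]$ and every bounded non-negative initial datum with finite Newtonian potential. No symmetry, monotonicity, smallness or finite mass is assumed. All these solutions obey $u\le C/t$ with an absolute constant $C$. In particular the mass conserving value $\alpha=1$ is not the threshold for blow-up, contrary to a conjecture of Krieger and Strain. The main step is a lower bound for the dissipation of the Fisher information, with a constant within ten percent of the best possible one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper concerns the Cauchy problem
\begin{equation}\label{eqn:model}
\partial_t u=a[u]\,\triangle u+\alpha u^2,\quad u(0,x)=u_0(x)\ge0,
\end{equation}
on $\R_{\ge0}\times\threed$, where $\alpha\ge0$ and
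$$
a[u]\eqdef(-\triangle)^{-1}u=G*u,\qquad G(x)\eqdef\frac1{4\pi|x|}.
$$
Formally, the mass of a solution evolves according to
\begin{equation}\label{eqn:mass}
\int_{\threed}u(t,x)\,dx=\int_{\threed}u_0(x)\,dx+(\alpha-1)\int_0^t\int_{\threed}u^2(s,x)\,dxds.
\end{equation}
Thus mass is lost if $\alpha<1$, conserved if $\alpha=1$, and created if $\alpha>1$.

Krieger and Strain \cite{KS} proposed \eqref{eqn:model} as an isotropic model for the spatially homogeneous Landau equation with Coulomb interaction. The latter is the case $\alpha=1$ of
\begin{equation}\label{Landau}
\partial_tf=\sum_{i,j}\bar a_{ij}(f)\partial_i\partial_jf+\alpha f^2,\qquad
\bar a_{ij}(f)\eqdef\frac1{8\pi|v|}\Big(\delta_{ij}-\frac{v_iv_j}{|v|^2}\Big)*f.
\end{equation}
They proved that \eqref{eqn:model} is globally well-posed for $\alpha<2/3$, for positive, radial, non-increasing data in $L^1\cap L^{2+}$ which satisfy a weighted $H^2$ condition. They also suggested that $\alpha=1$ is the threshold, and conjectured that finite time blow-up occurs for $\alpha>1$. As evidence they showed that for $\alpha>1$ the Dirichlet problem on a ball has no nontrivial non-negative global smooth solution.

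For radial non-increasing data, the range was extended to $\alpha<74/75$ by Gressman, Krieger and Strain \cite{GKS}, and to $\alpha=1$ by Gualdani and Guillen \cite{GG}. Gualdani and Zamponi \cite{GZ} constructed even weak solutions for $\alpha=1$. Guillen and Silvestre \cite{GS} then ruled out blow-up for the Landau equation, by lifting it to $\R^6$ and proving that the Fisher information decreases. Bowman and Ji \cite{BJ} carried this method over to \eqref{eqn:model} with $\alpha=1$. They obtained global solutions without symmetry, for bounded data with finite Fisher information and sufficiently many moments. See \cite{GGN} for a recent account of the subject. All of these results have $\alpha\le1$. For \eqref{Landau} one cannot go further: Chen \cite{Chen} constructed solutions which blow up in finite time for every $\alpha>1$ close enough to $1$.

We show that the isotropic model behaves differently, and that it does so for arbitrary data. Let $\la x\ra\eqdef\sqrt{1+|x|^2}$ and
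$$
m[f]\eqdef\int_{\threed}\frac{f(x)}{\la x\ra}\,dx .
$$
We call $f$ \emph{admissible} if $0\le f\in L^\infty(\threed)$ and $m[f]<\infty$. For bounded $f\ge0$ the last condition only says that $a[f]$ is not identically infinite, so it is needed to make sense of \eqref{eqn:model}. By a \emph{solution} on $[0,T]$ we mean a non-negative $u\in C^{1,2}((0,T]\times\threed)$ which satisfies the equation pointwise, with
$$
\sup_{0<t\le T}\big(\|u(t)\|_{L^\infty}+m[u(t)]\big)<\infty,\qquad u(t)\to u_0\ \text{ in }L^1_{\rm loc}\ \text{ as }t\to0 .
$$
A global solution is a solution on $[0,T]$ for every $T$. Our main result is

\begin{theorem}\label{thm:Main}
Let $0\le\alpha\le\frac{13}5$ and let $u_0$ be admissible. Then \eqref{eqn:model} has a unique global solution. Unless $u_0=0$, it is positive and smooth in $x$ for $t>0$. There is an absolute constant $C_*$, independent of $u_0$ and $\alpha$, such that
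\begin{equation}\label{eqn:universal}
\|u(t)\|_{L^\infty(\threed)}\le\frac{C_*}t,\qquad t>0 .
\end{equation}
\end{theorem}

The set of solutions is invariant under
\begin{equation}\label{eqn:scaling}
u(t,x)\mapsto\mu\,u(\mu t,x_0+\nu x),\qquad\mu,\nu>0,\quad x_0\in\threed .
\end{equation}
Hence the rate in \eqref{eqn:universal} is optimal among bounds which do not depend on the data. For data of finite mass we deduce

\begin{theorem}\label{thm:Mass}
Let $0\le\alpha\le\frac{13}5$ and $0\le u_0\in L^1\cap L^\infty(\threed)$, $u_0\ne0$. Then the mass is finite at all times and \eqref{eqn:mass} holds. If $\alpha\le1$, then
$$
\|u(t)\|_{L^q(\threed)}\le\|u_0\|_{L^1(\threed)}^{1/q}\,(C_*/t)^{1-1/q},\qquad1\le q\le\infty .
$$
If $\alpha>1$, then $\|u(t)\|_{L^1(\threed)}\to\infty$ as $t\to\infty$.
\end{theorem}

So for $1<\alpha\le13/5$ the mass does become unbounded, as on the ball, but only in infinite time. The data of \cite{KS} lie in $L^1\cap L^\infty$, and for them Theorem~\ref{thm:Mass} adds a rate to the decay proved there.

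Let us explain the number $13/5$. Write $\xi=\nabla\log u$ and $A=\nabla^2\log u$, and let a prime denote evaluation at a second point $x'$. Formally the Fisher information satisfies
$$
\frac d{dt}\int_{\threed}\frac{|\nabla u|^2}u\,dx=-\mathcal D(u)+3(\alpha-1)\int_{\threed}|\nabla u|^2\,dx,
$$
where
$$
\mathcal D(u)\eqdef\iint G(x-x')\,uu'\Big\{|A|^2+|A'|^2-\frac{(x-x')\cdot(A+A')(\xi-\xi')}{|x-x'|^2}\Big\}\,dxdx' .
$$
The monotonicity theorem of \cite{BJ} says that $\mathcal D\ge0$. We prove in Proposition~\ref{prop:ineq} that
\begin{equation}\label{eqn:introineq}
\mathcal D(u)\ge\frac{24}5\int_{\threed}|\nabla u|^2\,dx,
\end{equation}
with a coercive remainder. This absorbs the reaction term as long as $\alpha\le13/5$.

The doubling of variables, and the use of an inequality for even functions on the sphere, come from \cite{GS}. We use the latter with the constant found by Ji \cite{Ji}. The new ingredients are identities which express the local quantity $\int|\nabla u|^2$ as a two-point integral, and a sum of squares which combines them. Since we assume neither finite mass nor finite Fisher information, we also have to localize \eqref{eqn:introineq}. For the Landau equation, the fact that the Fisher information becomes finite instantaneously was proved in \cite{Ji2,DGGL}.

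\begin{remark}\label{rem:sharp}
We do not determine the optimal range of $\alpha$ for general data, and we do not expect $13/5$ to be optimal. However, for a Gaussian the ratio $\mathcal D(u)/\int|\nabla u|^2$ equals $16/3$. The constant in \eqref{eqn:introineq} is therefore at least $9/10$ of the best one, and no improvement of it could reach beyond $\alpha=25/9$.
\end{remark}

We write $X\lesssim Y$ if $X\le CY$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. Constants are absolute unless stated otherwise. Matrices carry the Hilbert--Schmidt norm, and integrals with no domain are over $\threed$.

Section~\ref{sec:local} contains the local theory for admissible data. In Section~\ref{sec:global} we prove \eqref{eqn:introineq}, localize it, and deduce the two theorems.

\section{Local existence theory}\label{sec:local}

In this section $0\le\alpha\le3$. We prove the following.

\begin{prop}\label{prop:local}
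There is an absolute constant $T_0>0$ such that, for every admissible $u_0\le1$, problem \eqref{eqn:model} has a solution on $[0,T_0]$ with $u\le2$. Two solutions on any interval $[0,T]$ with the same admissible datum coincide.
\end{prop}

By \eqref{eqn:scaling}, a solution can therefore be continued for as long as it stays bounded.

\subsection{Some useful facts}
Let $|f|$ be admissible. Splitting the convolution at $|x-y|=R$ and optimizing in $R$ gives
\begin{equation}\label{eqn:grad}
|\nabla a[f]|\le|\nabla G|*|f|\le2\big(\|f\|_{L^\infty}\,a[|f|]\big)^{1/2}.
\end{equation}
In particular, $\sqrt{a[f]}$ is $1$-Lipschitz if $0\le f\le1$. For such $f$ we also have
\begin{equation}\label{eqn:growth}
a[f](x)\lesssim m[f]+\big(m[f]\la x\ra\big)^{2/3}.
\end{equation}
Indeed, the region $|y|\ge2\la x\ra$ contributes $O(m[f])$. Its complement carries a mass $M\lesssim m[f]\la x\ra$, and a function with values in $[0,1]$ and mass $M$ has potential $O(M^{2/3})$.

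Next let $v(t)$ be admissible, uniformly for $t\in[0,T]$, and put $b=a[v]$. By the above, $b\lesssim\la x\ra^{2/3}$ and $|\nabla b|\lesssim\la x\ra^{1/3}$, with constants depending on $v$. Suppose that $h\in C^{1,2}((0,T]\times\threed)\cap C([0,T];L^1_{\rm loc})$ and
$$
\partial_th=b\triangle h+g,\qquad h,g\text{ bounded}.
$$
Let $\Phi(h)$ be one of $h$, $h^2$, $|h|$, $h_+$, with $\Phi'(0)=0$ in the last two cases. Convexity and integration by parts give, for $0\le\phi\in C_c^\infty$,
\begin{equation}\label{eqn:test}
\int\phi\,\Phi(h)\,dx\Big|_s^t\le\int_s^t\!\!\int\Phi(h)\big(b\triangle\phi+2\nabla b\cdot\nabla\phi-v\phi\big)+\phi\,\Phi'(h)g ,
\end{equation}
with equality if $\Phi(h)=h$. This extends to smooth $\phi\ge0$ with $|\nabla^j\phi|\lesssim\la x\ra^{-k-j}$ for $j\le2$. Here we may always take $k=4$, and we may take $k=1$ if $m[|h|]$ and $m[|g|]$ are bounded in time. In both cases the derivatives of a cutoff at radius $R$ contribute $O(R^{-2/3})$. We record three consequences.

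\smallskip
\emph{(i) Maximum principle.} If $h(0)\le0$ and $g\le Ch$ on $\{h>0\}$, then $h\le0$. To see this, take $\Phi(h)=h_+$ and $\phi=\la x\ra^{-4}$, and use Gronwall's inequality.

\smallskip
\emph{(ii) Initial values.} For $0\le\phi\in C_c^\infty$ we have
$$
\Big|\int\phi\,(h(t)-h(0))\Big|\le C_\phi t,\qquad\int\phi\,h(t)^2\le\int\phi\,h(0)^2+C_\phi t .
$$
The constant involves only local bounds for $h,g,v,b,\nabla b$. These two inequalities pass to bounded pointwise limits, and together they imply $h(t)\to h(0)$ in $L^2_{\rm loc}$.

\smallskip
\emph{(iii) Evolution of potentials.} Let $m[|h|]$ and $m[|g|]$ be bounded in time. Take $\phi(y)=\frac1{4\pi}(\eps^2+|x-y|^2)^{-1/2}$ and let $\eps\to0$. In time integrated form, we get
\begin{equation}\label{eqn:at}
\partial_ta[h]=\mathcal B(v,h)+a[g],\qquad\partial_ta[|h|]\le\mathcal B(v,|h|)+a[|g|],
\end{equation}
where
$$
\mathcal B(v,h)(x)\eqdef-a[v](x)h(x)-a[vh](x)-2\int\nabla G(x-y)\cdot\nabla a[v](y)\,h(y)\,dy .
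$$

To estimate $\mathcal B$, fix a nonzero admissible $u_0\le1$ and set
$$
a_0\eqdef a[u_0],\qquad\|f\|_X\eqdef\|f\|_{L^\infty}+\big\|a[|f|]/a_0\big\|_{L^\infty}.
$$
By \eqref{eqn:grad}, $|\nabla a[v](y)|\le2\|v\|_X(\sqrt{a_0(x)}+|x-y|)$. Applying \eqref{eqn:grad} also to $h$, we find for $v$ and $h$ of any sign that
\begin{equation}\label{eqn:bilinear}
|\mathcal B(v,h)|\lesssim\|v\|_X\big(\|h\|_{L^\infty}a_0+a[|h|]\big)\le\|v\|_X\|h\|_X\,a_0 .
\end{equation}
If $u\le1$ is a solution, we may use this at each time with $u(t)$ in place of $u_0$. Hence
\begin{equation}\label{eqn:loglip}
|\partial_ta[u]|\lesssim a[u],\qquad e^{-C|t-s|}a[u(s)]\le a[u(t)]\le e^{C|t-s|}a[u(s)].
\end{equation}
In particular the only solution with datum $0$ is $u=0$. From now on $u_0\ne0$.

\begin{lemma}\label{lem:interior}
Suppose that $b\approx a_0$, $|\nabla b|\lesssim\sqrt{a_0}$ and $|\partial_tb|\lesssim a_0$. Let $0\le u\le2$ solve $\partial_tu=b\triangle u+\alpha u^2$ up to a time $t\le1$. Put $\rho(x)=\frac14\sqrt{ta_0(x)}$ and $Q=(t/2,t]\times B_{\rho(x)}(x)$. Then for $j\le2$,
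\begin{equation}\label{eqn:interior}
|\nabla^ju(t,x)|\lesssim\frac{\rho(x)^{-j}}{|Q|}\int_Qu .
\end{equation}
If $b=a[u]$, then this holds for every $j$, and $|\nabla^jb|\lesssim\rho^{-j}b$, with constants depending on $j$. Moreover
\begin{equation}\label{eqn:laplace}
\|a_0\triangle u(t)\|_X\lesssim t^{-1}\sup_{s\le t}\|u(s)\|_X .
\end{equation}
\end{lemma}

\begin{proof}
Rescale $Q$ to a cylinder of unit size. The equation becomes $\partial_tu=\tilde b\triangle u+\tilde cu$, where $\tilde b\approx1$ has bounded Lipschitz norm and $\tilde c=\alpha tu$ is bounded. We use three classical interior estimates for such equations \cite{Lieberman}. Bounded solutions are H\"older continuous. Non-negative solutions are bounded by their $L^1$ norm. If the coefficients are H\"older continuous, then the H\"older norms of $\partial_tu$ and $\nabla^2u$ are bounded by $\sup|u|$. The first estimate shows that $\tilde c$ is H\"older continuous, and the other two then give \eqref{eqn:interior}.

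If $b=a[u]$, then $-\triangle\tilde b=tu$ in the rescaled variables. Higher derivatives are obtained by alternating the parabolic Schauder estimates for $u$ with the elliptic ones for $\tilde b$ and its time differences.

Finally, $\rho$ is $\frac14$-Lipschitz, so
$$
\rho(x)^{-3}\mathbf 1_{|x-y|<\rho(x)}\lesssim\rho(y)^{-3}\mathbf 1_{|x-y|<2\rho(y)} .
$$
The average of $G(z-\cdot)$ over a ball centered at $y$ is at most $G(z-y)$. Thus \eqref{eqn:interior} with $j=2$ and Fubini's theorem give \eqref{eqn:laplace}.
\end{proof}

By \eqref{eqn:loglip}, Lemma~\ref{lem:interior} and the strong maximum principle, solutions are positive and smooth in $x$ for $t>0$.

We call a solution on $[0,T]$ \emph{tame} if $u\approx\la x\ra^{-4}$, with constants which may depend on $u$. If $u_0\approx\la x\ra^{-4}$, then $u$ is tame, by comparison with $C^{\pm1}e^{\pm Ct}\la x\ra^{-4}$. For a tame solution $a[u]\approx\la x\ra^{-1}$. Lemma~\ref{lem:interior} therefore gives
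\begin{equation}\label{eqn:tame}
|\nabla^ju|\le C_j\la x\ra^{j/2}u,\qquad|\nabla^ja[u]|\le C_j\la x\ra^{j/2}a[u],
\end{equation}
locally uniformly for $t\in(0,T]$. The constants here depend on $u$, and they will serve only to justify integrations by parts.

\subsection{The iteration scheme}
Let $u^{(0)}(t)=u_0$, and define $u^{(j)}$ for $j\ge1$ by solving
\begin{equation}\label{eqn:iter}
\partial_tu=a[v]\triangle u+\alpha u^2,\qquad u(0)=u_0,
\end{equation}
with $v=u^{(j-1)}$. We claim that for suitable absolute constants $C_1$ and $T_0\le\min\{\frac16,\frac1{2C_1}\}$, every iterate $v$ satisfies on $[0,T_0]$
\begin{equation}\label{eqn:hyp}
0\le v\le2,\qquad a[v(0)]=a_0,\qquad|\partial_ta[v]|\le C_1a_0 .
\end{equation}

This is clear for $u^{(0)}$. Assume it for $v$. Then $\frac12a_0\le a[v]\le\frac32a_0$ and $\|v\|_X\le4$. The solutions of \eqref{eqn:iter} on balls $B_R$, with zero boundary values, increase with $R$ and lie between $0$ and $(1-3t)^{-1}\le2$. By the interior estimates and (ii), their limit $u$ is a classical solution of \eqref{eqn:iter} with datum $u_0$.

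Testing with $\phi=\la x\ra^{-1}\la\eps x\ra^{-3}$ in \eqref{eqn:test} and letting $\eps\to0$ shows that $m[u(t)]$ is bounded. Now \eqref{eqn:at} and \eqref{eqn:bilinear} give
$$
|\partial_ta[u]|\le C(a_0+a[u]),
$$
where $C$ does not depend on $C_1$. If $T_0$ is small, it follows that $a[u]\le2a_0$. So $u$ satisfies \eqref{eqn:hyp} provided $C_1\ge3C$. This proves the claim.

\subsection{Convergence and uniqueness}
Let $v_1,v_2$ satisfy \eqref{eqn:hyp}, and let $u_1,u_2$ be corresponding solutions of \eqref{eqn:iter} which also satisfy \eqref{eqn:hyp}. Define
$$
\mathcal N(f)\eqdef\sup_{0<t\le T_0}\|f(t)\|_X,\qquad
\mathcal P(f)\eqdef\sup_{0<t\le T_0}\Big\|\frac{a[f(t)]}{t\,a_0}\Big\|_{L^\infty}.
$$
Both are finite for $k=v_1-v_2$ and for $h=u_1-u_2$. We have
$$
\partial_th=a[v_1]\triangle h+g,\qquad g=\alpha(u_1+u_2)h+a[k]\triangle u_2 .
$$
By \eqref{eqn:laplace}, $\mathcal N(g)\lesssim\mathcal N(h)+\mathcal P(k)$. The maximum principle, the inequality in \eqref{eqn:at}, and \eqref{eqn:bilinear} give $\mathcal N(h)\lesssim T_0(\mathcal N(h)+\mathcal N(g))$. Hence, for small $T_0$,
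$$
\mathcal N(h)\lesssim T_0\,\mathcal P(k).
$$
On the other hand, subtracting the identities \eqref{eqn:at} for $u_1$ and $u_2$ yields
$$
\partial_ta[h]=\mathcal B(v_1,h)+\mathcal B(k,u_2)+\alpha\,a[(u_1+u_2)h].
$$
Thus $\mathcal P(h)\lesssim\mathcal N(h)+\mathcal N(k)$. For a small absolute $T_0$ we conclude that
\begin{equation}\label{eqn:contract}
\mathcal N(h)+\sqrt{T_0}\,\mathcal P(h)\le\tfrac12\big(\mathcal N(k)+\sqrt{T_0}\,\mathcal P(k)\big).
\end{equation}
The iterates therefore converge in the norm $\mathcal N$. By the interior estimates, their limit is a solution of \eqref{eqn:model}.

Given two solutions with the same datum, rescale so that both are at most $1$. By \eqref{eqn:loglip} they satisfy \eqref{eqn:hyp}, if $C_1$ was chosen large enough. Then \eqref{eqn:contract} with $v_i=u_i$ shows that they agree up to time $\min\{T,T_0\}$, and we can repeat the argument from there. Proposition~\ref{prop:local} is proved.

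\section{Global existence theory}\label{sec:global}

In Section~\ref{sec:ineq} we prove the inequality \eqref{eqn:introineq}. In Section~\ref{sec:fisher} we turn it into a differential inequality for a weighted Fisher information, and in Section~\ref{sec:past} we control the error term. The theorems are proved in Section~\ref{sec:proofs}.

\subsection{The dissipation inequality}\label{sec:ineq}
For a pair of points write
$$
x=z+y,\qquad x'=z-y,\qquad y=r\omega,\quad r\ge0,\quad\omega\in\mathbb S^2 .
$$
Given a smooth $f>0$, let $\xi=\nabla\log f$ and $A=\nabla^2\log f$, and put
$$
\zeta\eqdef\xi+\xi',\quad\eta\eqdef\xi-\xi',\quad q\eqdef\eta/r,\quad S\eqdef A+A',\quad D\eqdef A-A' .
$$
With $F=ff'$ we then have
\begin{equation}\label{eqn:structure}
\zeta=\nabla_z\log F,\quad\eta=\nabla_y\log F,\quad S=\nabla_z\zeta=\nabla_y\eta,\quad D=\nabla_y\zeta=\nabla_z\eta .
\end{equation}
For a function $g$ of two points, define
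$$
\av{g}\eqdef\iint g\,G(x-x')\,ff'\,dxdx'=\frac1\pi\int_{\threed}\int_{\mathbb S^2}\int_0^\infty gF\,r\,dr\,d\omega\,dz .
$$
Finally set
$$
\mathcal L\eqdef|S|^2+|D|^2-\omega\cdot Sq,\qquad E\eqdef|S|^2+|D|^2+|q|^2 ,
$$
so that $\av{\mathcal L}=2\mathcal D(f)$.

\begin{prop}\label{prop:ineq}
There is an absolute constant $c_0\in(0,\frac12)$ with the following property. Let $f>0$ be smooth and rapidly decreasing, and let every derivative of $\log f$ grow at most polynomially. Then
$$
\av{\mathcal L}\ge\frac{48}5\int|\nabla f|^2\,dx+2c_0\av{E}.
$$
\end{prop}

The next lemma is due to Ji \cite{Ji}, who improved the constant of \cite{GS}. We include its short proof.

\begin{lemma}\label{lem:sphere}
If $\psi\in C^\infty(\mathbb S^2)$ is even, then
$$
\int_{\mathbb S^2}|\nabla^2\psi|^2e^\psi\ge\frac92\int_{\mathbb S^2}|\nabla\psi|^2e^\psi .
$$
\end{lemma}

\begin{proof}
Let $g=|\nabla\psi|^2$ and $h=\triangle\psi$. Let $U$ and $V$ be the trace-free parts of $\nabla^2\psi$ and $\nabla\psi\otimes\nabla\psi$, so that $|V|^2=g^2/2$. Take the divergences of $e^\psi(h\nabla\psi-\nabla^2\psi\nabla\psi)$ and of $e^\psi g\nabla\psi$. They show that
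$$
B_1=\tfrac12h^2-|U|^2-g+\tfrac12hg-U:V,\qquad B_2=2hg+2\,U:V+g^2
$$
have zero integral against $e^\psi$. Now
$$
|\nabla^2\psi|^2-\tfrac92g+\tfrac34B_1+\tfrac14B_2=\tfrac78\big[(h+\tfrac12g)^2-6g\big]+\tfrac14\big|U-\tfrac12V\big|^2 .
$$
The integral of the square bracket against $e^\psi$ is $4\int(\triangle e^{\psi/2})^2-24\int|\nabla e^{\psi/2}|^2$. This is non-negative, because the first nonzero eigenvalue of $-\triangle$ on even functions is $6$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ineq}]
Let $\Pi=I-\omega\otimes\omega$ and $s=\zeta\cdot\omega$. We use the scalars
$$
\sigma=\omega\cdot S\omega,\quad\tau=\omega\cdot D\omega,\quad\kappa=q\cdot\omega,\quad n=s^2,\quad p=s\,(\eta\cdot\omega),
$$
the tangent vectors
$$
\beta=\Pi S\omega,\qquad\theta=\Pi q,\qquad P=s\,\Pi\zeta,
$$
and the tangential tensor $H=\Pi S\Pi-\kappa\Pi$, with trace $h$. In this notation
$$
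\mathcal L=\sigma^2-\sigma\kappa+2\kappa^2+2\kappa h+|H|^2+2|\beta|^2-\beta\cdot\theta+|D|^2 .
$$

\emph{Step 1: integration by parts.} All of the quantities above, and also $D/r$, are smooth in $(z,r,\omega)$ up to $r=0$ and grow at most polynomially. For such fields $Y$ and functions $g$ we have
\begin{align}
\av{\dv_zY+\zeta\cdot Y}&=0,\tag{a}\\
\av{r^{-1}\partial_rg+\kappa g}&=-\frac1\pi\int_{\threed}\int_{\mathbb S^2}f(z)^2g(z,0,\omega)\,d\omega dz,\tag{b}\\
\av{\dv_\perp Y+\eta\cdot Y}&=0\quad\text{if }Y\cdot\omega=0 .\tag{c}
\end{align}
Here $\perp$ refers to differentiation along the sphere $|y|=r$. We claim that
\begin{equation}\label{eqn:identities}
\av{N_1}=\frac{16}3\int|\nabla f|^2,\qquad\av{N_2}=\frac{32}3\int|\nabla f|^2,\qquad\av{Z_i}=0\quad(1\le i\le5),
\end{equation}
where
\begin{align*}
N_1&=2\sigma\kappa+\kappa n, & N_2&=2\kappa^2+\kappa h+\beta\cdot\theta+P\cdot\theta,\\
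Z_1&=\kappa h-\beta\cdot\theta+|\theta|^2, & Z_2&=\sigma^2+\sigma\kappa+\sigma n+\kappa n-\tau^2-\tau p,\\
Z_3&=3\sigma n+n^2, & Z_4&=\sigma n+\kappa n+2\tau p+p^2,
\end{align*}
and
$$
Z_5=|P|^2+3\beta\cdot P+|\beta|^2-\sigma h-2\sigma\kappa .
$$
All derivatives below are read off from \eqref{eqn:structure}.

\emph{The term $N_1$.} Rule (a) with $Y=\kappa s\omega$ gives
\begin{equation}\label{eqn:aux}
\av{\tau s/r}=-\av{\sigma\kappa+\kappa n}.
\end{equation}
At $r=0$ we have $\zeta=2\xi(z)$. So rule (b) with $g=n$ gives $\av{2\tau s/r+\kappa n}=-\frac{16}3\int|\nabla f|^2$. Now insert \eqref{eqn:aux}.

\emph{The term $N_2$.} Let $J=2r^{-1}D\omega\cdot\Pi\zeta+\kappa|\Pi\zeta|^2$. Rule (b) with $g=|\Pi\zeta|^2$ gives $\av{J}=-\frac{32}3\int|\nabla f|^2$. Since $\dv_z(\Pi\zeta)=h+2\kappa$, rule (a) with $Y=\kappa\Pi\zeta+(\theta\cdot\zeta)\omega$ gives $\av{J+N_2}=0$.

\emph{The term $Z_1$.} We have $\dv_\perp(\Pi\eta)=h$ and $\nabla_\perp\kappa=(\beta+\theta)/r$. Rule (c) with $Y=\kappa\Pi\eta$ and rule (b) with $g=|\Pi\eta|^2$ give
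$$
\av{\kappa h+\beta\cdot\theta+|\theta|^2+\kappa|\Pi\eta|^2}=0,\qquad\av{2\beta\cdot\theta+\kappa|\Pi\eta|^2}=0 .
$$
Subtract the second identity from the first.

\emph{The term $Z_2$.} Rule (a) with $Y=\sigma s\omega$ and rule (b) with $g=r\tau s$ give
$$
\av{s\,\omega\cdot\nabla_z\sigma+\sigma^2+\sigma n}=0,\qquad\av{s\,\partial_r\tau+\tau s/r+\tau^2+\tau p}=0 .
$$
Subtract, and use $\omega\cdot\nabla_z\sigma=\partial_r\tau$ and \eqref{eqn:aux}.

\emph{The terms $Z_3$, $Z_4$, $Z_5$.} For $Z_3$ use (a) with $Y=s^3\omega$. For $Z_4$ use (b) with $g=rn\,(\eta\cdot\omega)$. For $Z_5$ use (a) with
$$
Y=n\,\Pi\zeta+s\beta-s(h+2\kappa)\omega .
$$
Here the third derivatives cancel, because $\dv_z\beta=\omega\cdot\nabla_z(h+2\kappa)$. This proves \eqref{eqn:identities}.

For fixed $z$ and $r$, the function $\psi(\omega)=\log F(z,r\omega)$ is even. Its gradient and Hessian on $\mathbb S^2$ are $r^2\theta$ and $r^2H$. By Lemma~\ref{lem:sphere},
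\begin{equation}\label{eqn:Z6}
\av{Z_6}\ge0,\qquad Z_6\eqdef|H|^2-\tfrac92|\theta|^2 .
\end{equation}

\emph{Step 2: a sum of squares.} Define
$$
\mathcal Q\eqdef100\mathcal L-50N_1-65N_2-132Z_1+23Z_2+3Z_3+2Z_4+4Z_5-92Z_6 .
$$
By \eqref{eqn:identities} and \eqref{eqn:Z6},
$$
100\av{\mathcal L}\ge960\int|\nabla f|^2+\av{\mathcal Q}.
$$
It remains to show that $\mathcal Q\gtrsim E$ pointwise. Collecting terms,
\begin{align*}
\mathcal Q={}&123\sigma^2-185\sigma\kappa+70\kappa^2+34\sigma n-25\kappa n+3n^2-4\sigma h+3\kappa h+8|H|^2\\
&+204|\beta|^2-33\beta\cdot\theta+282|\theta|^2+12\beta\cdot P-65P\cdot\theta+4|P|^2\\
&+100|D|^2-23\tau^2-19\tau p+2p^2 .
\end{align*}
Let $H^\circ=H-\frac h2\Pi$, so that $|H|^2=|H^\circ|^2+\frac12h^2$. Completing the squares,
\begin{align*}
\mathcal Q={}&8|H^\circ|^2+\big(2h-\sigma+\tfrac34\kappa\big)^2+\tfrac1{12}(6n+34\sigma-25\kappa)^2\\
&+\tfrac1{48}\big(1232\sigma^2-2008\sigma\kappa+833\kappa^2\big)\\
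&+\big|2P+3\beta-\tfrac{65}4\theta\big|^2+\tfrac1{16}\big(3120|\beta|^2+1032\beta\cdot\theta+287|\theta|^2\big)\\
&+\tfrac18(4p-19\tau)^2+100|D|^2-\tfrac{545}8\tau^2 .
\end{align*}
The two binary forms are positive definite, since
$$
1004^2=1008016<1026256=1232\cdot833,\qquad516^2<3120\cdot287 .
$$
Also $\tau^2\le|D|^2$. Therefore
$$
\mathcal Q\gtrsim\sigma^2+\kappa^2+|H|^2+|\beta|^2+|\theta|^2+|D|^2\gtrsim E ,
$$
which completes the proof.
\end{proof}

For $f=e^{-|x|^2}$ we have $\mathcal L=2\kappa^2=N_2$ pointwise. By \eqref{eqn:identities}, this gives the value $16/3$ quoted in Remark~\ref{rem:sharp}.

\subsection{The localized Fisher information}\label{sec:fisher}
From now on $0\le\alpha\le13/5$. Fix $K$ so large that $(1-c_0)e^{1/(8K)}\le1-c_0/2$, and put
$$
\chi(x)\eqdef e^{-K|x|^2},\qquad w\eqdef\chi^2*e^{-\la\cdot\ra}.
$$
Then $w\approx e^{-\la x\ra}$, $|\nabla w|\le w$, and $|\nabla^jw|\lesssim w$ for $j\le4$. We also need the symmetric weight
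$$
W(x,x')\eqdef\int\chi(x-x_0)\chi(x'-x_0)\,e^{-\la x_0\ra}\,dx_0=w(z)\,e^{-2Kr^2}.
$$
In two-point integrals, $w$ stands for $w(x)$. Since $e^{-r}w\le w(z)\le e^rw$ and $r-2Kr^2\le1/(8K)$,
\begin{equation}\label{eqn:W}
(1-c_0)W\le\Big(1-\frac{c_0}2\Big)w,\qquad|w-W|\lesssim w\min\{1,r\},\qquad|\nabla_{x'}W|\lesssim w .
\end{equation}

\begin{prop}\label{prop:fisher}
Let $u$ be a tame solution, $a=a[u]$, and $\mathcal F(t)\eqdef\int w\,|\nabla u|^2/u\,dx$. There are absolute constants $c,C>0$ such that for $t>0$,
$$
\frac d{dt}\mathcal F+c\,\mathcal F^2\le C\int wau\,dx .
$$
\end{prop}

\begin{proof}
We use the notation of Section~\ref{sec:ineq} with $f=u(t)$. All integrals below converge, and all integrations by parts are justified, by \eqref{eqn:tame} and the decay of $w$ and $W$. Set
$$
N_w=\int w|\nabla u|^2,\qquad\mathcal H=\int wau|A|^2,\qquad\mathcal K=\int wau|\xi|^4 .
$$
Lower order terms will be bounded by
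$$
\mathcal E=\int wau\,(1+|\xi|)(1+|A|+|\xi|^2).
$$
For example,
\begin{equation}\label{eqn:u2}
\int wu^2=-\int a\,\triangle(wu)\lesssim\mathcal E .
\end{equation}

\emph{Step 1: the time derivative.} A direct computation from \eqref{eqn:model} gives
$$
(\partial_t-a\triangle)(u|\xi|^2)=-2au|A|^2+2(\xi\cdot\nabla a)\triangle u+3\alpha|\nabla u|^2 .
$$
We integrate this against $w$. Since $\triangle(wa)=-wu+2\dv(a\nabla w)-a\triangle w$, we have
$$
\int wa\,\triangle(u|\xi|^2)=-N_w+O(\mathcal E).
$$
Next, integrate by parts and use $u\,\xi\otimes\xi=\nabla^2u-uA$ to get
\begin{align*}
\int w(\xi\cdot\nabla a)\triangle u={}&-\int wu\,\big(A\xi\cdot\nabla a-A:\nabla^2a\big)-\int w\,\nabla^2a:\nabla^2u\\
&+\int a\dv\big(u(\xi\cdot\nabla w)\xi\big).
\end{align*}
The last integral is $O(\mathcal E)$. For the middle one, $-\triangle a=u$ and \eqref{eqn:u2} give
$$
\int w\,\nabla^2a:\nabla^2u=N_w+\frac12\int u^2\triangle w+\sum_{i,j}\int a\,\partial_i\partial_j(u\,\partial_i\partial_jw)=N_w+O(\mathcal E).
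$$
For the first one we write $\nabla a=\nabla G*u$ and $\nabla^2a=\nabla G*\nabla u$. Since $\nabla G(x-x')=-G(x-x')\,\omega/(2r)$, this gives
$$
A\xi\cdot\nabla a-A:\nabla^2a=-\frac12\int G(x-x')\,(\omega\cdot Aq)\,u'\,dx' .
$$
Altogether,
\begin{equation}\label{eqn:Fprime}
\frac d{dt}\mathcal F=3(\alpha-1)N_w-\av{w\,(2|A|^2-\omega\cdot Aq)}+O(\mathcal E).
\end{equation}

\emph{Step 2: localizing the inequality.} Apply Proposition~\ref{prop:ineq} to $\chi(\cdot-x_0)u$. Passing from $u$ to this function replaces $(S,D,q)$ by $(S-4KI,D,q-4K\omega)$. By Young's inequality, the new value of $\mathcal L-2c_0E$ is at most the old value of $\mathcal L-c_0E$ plus a constant. Moreover
$$
\int|\nabla(\chi u)|^2=\int\chi^2|\nabla u|^2-\int u^2\chi\triangle\chi .
$$
Multiply by $e^{-\la x_0\ra}$, integrate in $x_0$, and use \eqref{eqn:u2}. The result is
$$
\av{W(\mathcal L-c_0E)}\ge\frac{48}5N_w-C\mathcal E .
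$$
Exchanging $x$ and $x'$ preserves $W$ and reverses both $\omega$ and $q$. Since $|S|^2+|D|^2=2|A|^2+2|A'|^2$, the last inequality becomes
\begin{equation}\label{eqn:localized}
\av{W\big(2(1-c_0)|A|^2-\omega\cdot Aq\big)}\ge\frac{24}5N_w+\frac{c_0}2\av{W|q|^2}-C\mathcal E .
\end{equation}

\emph{Step 3: changing the weight.} We claim that
\begin{equation}\label{eqn:change}
\big|\av{(w-W)\,\omega\cdot Aq}\big|\le\frac{c_0}2\mathcal H+C\mathcal E .
\end{equation}
Write $q=\xi/r-\xi'/r$. By \eqref{eqn:W} the first part contributes $O(\mathcal E)$. We split the second part with a smooth cutoff $\vartheta(r)$, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. For $r\le2$ we have $w\approx w'$, so the piece containing $\vartheta$ is at most
$$
C\av{\sqrt{ww'}\,|A||\xi'|}\le\frac{c_0}2\mathcal H+C\int wau|\xi|^2 .
$$
In the other piece we write $u'\xi'=\nabla u(x')$ and integrate by parts in $x'$. By \eqref{eqn:W},
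$$
\big|\nabla_{x'}\big[(1-\vartheta)(w-W)\,G(x-x')\,\omega/r\big]\big|\lesssim w\,G(x-x').
$$
So this piece is $O(\int wau|A|)$, and \eqref{eqn:change} follows.

Now $3(\alpha-1)\le24/5$, and $2w-2(1-c_0)W\ge c_0w$ by \eqref{eqn:W}. Combining \eqref{eqn:Fprime}, \eqref{eqn:localized} and \eqref{eqn:change}, we obtain
\begin{equation}\label{eqn:Fdiss}
\frac d{dt}\mathcal F+\frac{c_0}2\Big(\mathcal H+\av{W|q|^2}\Big)\le C\mathcal E .
\end{equation}

\emph{Step 4: the quartic term.} We have
$$
\mathcal K=-\int u\dv\big(wa|\xi|^2\xi\big)\le C\sqrt{\mathcal H\mathcal K}+C\mathcal E+\frac12\av{w\,|\xi|^2\,\xi\cdot\omega/r}.
$$
In the last term, replacing $w$ by $W$ costs $O(\mathcal E)$. By symmetry,
\begin{align*}
2\av{W|\xi|^2\,\xi\cdot\omega/r}&=\av{W\big(|\xi|^2\xi-|\xi'|^2\xi'\big)\cdot\omega/r}\\
&\lesssim\av{W|q|\big(|\xi|^2+|\xi'|^2\big)}\lesssim\av{W|q|^2}^{1/2}\mathcal K^{1/2}.
\end{align*}
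Hence $\mathcal K\lesssim\mathcal H+\av{W|q|^2}+\mathcal E$. Young's inequality gives $\mathcal E\le\eps(\mathcal H+\mathcal K)+C_\eps\int wau$ for every $\eps>0$. Thus \eqref{eqn:Fdiss} implies
$$
\frac d{dt}\mathcal F+c\,\mathcal K\le C\int wau .
$$
Finally $\mathcal F^2\le\mathcal K\int wu/a$ by Cauchy--Schwarz, and
$$
\int\frac{wu}a=\int\big(\nabla w\cdot\nabla\log a-w|\nabla\log a|^2\big)\le\frac14\int w\lesssim1 .
$$
The proposition follows.
\end{proof}

\subsection{Controlling the potential at earlier times}\label{sec:past}
To use Proposition~\ref{prop:fisher} we need to know that if the potential is small at some time, then it was not much larger before. For $\alpha<1$ this requires a bound on the loss of mass, which comes from the next lemma. For $f$ a power of $u$, the lemma is the non-local inequality of \cite{GKS} improved by a factor of $3$. The gain comes from inserting a reflection, a device which H\'elein \cite{Helein} used to prove the isoperimetric inequality.

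\begin{lemma}\label{lem:poincare}
If $u$ is admissible, continuous and positive, and $f\in C^\infty_c(\threed)$, then
$$
3\int f^2\le\int\frac{a[u]}u|\nabla f|^2 .
$$
\end{lemma}

\begin{proof}
Consider the matrix kernel
$$
M(x)=G(x)\Big(I-2\frac{x\otimes x}{|x|^2}\Big)=\frac1{2\pi}\nabla^2|x|-G(x)I .
$$
It is $G$ times an orthogonal matrix, and $\dv M=3\nabla G$ in the sense of distributions. Therefore
$$
3\int f^2=\int\nabla f\cdot(M*\nabla f)\le\iint G(x-x')\,|\nabla f|\,|\nabla f'|\,dxdx' .
$$
Now use $2|\nabla f||\nabla f'|\le\frac{u'}u|\nabla f|^2+\frac u{u'}|\nabla f'|^2$.
\end{proof}

\begin{lemma}\label{lem:past}
There is an absolute constant $\delta\in(0,1)$ with the following property. Let $T\ge1$, and let $u\le1$ be a tame solution on $[0,T]$ with $m[u(T)]\le\delta\,T^{-19/10}$. Then on $[0,T]$,
\begin{equation}\label{eqn:past}
m[u(t)]\le T^{-3/2},\qquad a[u(t)]\lesssim T^{-1}\la x\ra^{2/3}.
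\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eqn:growth}, the first bound implies the second. Put $a=a[u]$, $\phi=\la x\ra^{-1}$ and $m_k(t)=\int\phi u^k$. If the lemma fails, there is $t_1\in[0,T)$ such that $m_1(t_1)=T^{-3/2}$ and \eqref{eqn:past} holds on $[t_1,T]$. We show that then
\begin{equation}\label{eqn:loss}
m_1(t_1)\lesssim T^{2/5}m_1(T).
\end{equation}
This is a contradiction if $\delta$ is small.

We work on $[t_1,T]$, where $a\phi^2\lesssim1/T$. By \eqref{eqn:test} and symmetrization,
$$
\frac{dm_1}{dt}=(\alpha-1)m_2+\int au\triangle\phi+\iint uu'\,\nabla G(x-x')\cdot\big(\nabla\phi(x)-\nabla\phi(x')\big)\,dxdx' .
$$
For $|x|\le|x'|$ we have $|\nabla\phi(x)-\nabla\phi(x')|\lesssim|x-x'|\phi(x)^3$. This follows from the mean value theorem if $|x-x'|\le\la x\ra/2$, and from $|\nabla\phi|\le\phi^2$ otherwise. So the last two terms are $O(\int au\phi^3)$, and
\begin{equation}\label{eqn:m1}
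\frac{dm_1}{dt}\ge(\alpha-1)m_2-\frac CTm_1 .
\end{equation}
If $\alpha\ge1$, this already gives \eqref{eqn:loss}.

Let $\alpha<1$. Integration by parts gives
$$
\frac{dm_2}{dt}=(2\alpha-1)m_3-2\int\phi a|\nabla u|^2-4\int au\,\nabla\phi\cdot\nabla u-\int au^2\triangle\phi .
$$
By \eqref{eqn:tame} and a cutoff, Lemma~\ref{lem:poincare} applies to $f=\phi^{1/2}u^{3/2}$. It reads
$$
3m_3\le\int\phi a\,\big|\tfrac32\nabla u+\tfrac12u\nabla\log\phi\big|^2 .
$$
Since $\frac52<\frac83$, Young's inequality now yields
$$
\frac{dm_2}{dt}\le\Big(2\alpha-1-\frac52\Big)m_3+\frac CTm_2 .
$$
Let $\varrho=m_2/m_1\le1$. Using $m_2^2\le m_1m_3$ and \eqref{eqn:m1}, we find
$$
\frac{d\varrho}{dt}\le-\Big(\frac52-\alpha\Big)\varrho^2+\frac CT\varrho,\qquad\text{hence}\qquad
\varrho(t)\le\frac1{1+(\frac52-\alpha)(t-t_1)}+\frac CT .
$$
By \eqref{eqn:m1}, $\frac d{dt}\log m_1\ge-(1-\alpha)\varrho-C/T$. Since $(1-\alpha)/(\frac52-\alpha)\le\frac25$, integration over $[t_1,T]$ gives \eqref{eqn:loss}.
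\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}
The preceding estimates combine into the following statement.

\begin{lemma}[Key Lemma]\label{lem:key}
There is an absolute constant $C_*$ with the following property. If $u\le1$ is a tame solution on $[0,T]$ and $u(T,x_0)\ge\frac14$ for some $x_0$, then $T\le C_*$.
\end{lemma}

\begin{proof}
We may assume $T\ge1$. The scaling \eqref{eqn:scaling} with $\mu=1$ preserves the hypotheses and multiplies the potential by $\nu^{-2}$. So we may also assume that $x_0=0$ and
$$
a[u(T)](0)=\lambda^2,\qquad\text{where}\quad4\pi\lambda^2=\delta\,T^{-19/10}.
$$
Then $m[u(T)]\le4\pi\lambda^2$, and Lemma~\ref{lem:past} gives $\int wau\lesssim T^{-5/2}$ on $[0,T]$. By Proposition~\ref{prop:fisher},
$$
\frac d{dt}\mathcal F+c\,\mathcal F^2\le CT^{-5/2}\quad\text{on }(0,T].
$$
For $0<t_0<T$, the function $\frac1{c(t-t_0)}+(C/c)^{1/2}T^{-5/4}$ is a supersolution on $(t_0,T]$. Letting $t_0\to0$, we get $\mathcal F(T)\lesssim1/T$.

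On the other hand, \eqref{eqn:loglip} and Lemma~\ref{lem:interior} on the interval $[T-1,T]$ give $|\nabla u(T)|\lesssim a[u(T)]^{-1/2}$. By \eqref{eqn:grad}, $a[u(T)]^{1/2}\ge\lambda/2$ on $B_{\lambda/2}(0)$. Hence $u(T)\ge\frac18$ on a ball of radius comparable to $\lambda$ around the origin. Sobolev's inequality for $\sqrt{wu}$ now gives
$$
T^{-19/20}\approx\lambda\lesssim\|wu(T)\|_{L^3}\lesssim\mathcal F(T)+\int wu(T)\lesssim T^{-1}.
$$
So $T$ is bounded by an absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Uniqueness, positivity and smoothness were established in Section~\ref{sec:local}.

First let $u$ be a tame solution on some interval $[0,T]$, and put
$$
\Lambda=\sup_{0<t\le T}t\,\|u(t)\|_{L^\infty}\in(0,\infty).
$$
Choose $(t_0,x_0)$ with $t_0u(t_0,x_0)\ge\Lambda/2$, and let $\mu=t_0/(2\Lambda)$. Then
$$
\tilde u(t,x)=\mu\,u\big(\tfrac12t_0+\mu t,x\big)
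$$
is a tame solution on $[0,\Lambda]$, with $\tilde u\le1$ and $\tilde u(\Lambda,x_0)\ge\frac14$. By Lemma~\ref{lem:key}, $\Lambda\le C_*$. Together with Proposition~\ref{prop:local}, this proves the theorem when $u_0\approx\la x\ra^{-4}$.

Now let $u_0\ne0$ be any admissible datum. In the rest of the proof, constants may depend on $u_0$ and on the time interval. Let $u_n$ be the global solution with datum
$$
u_{0,n}=\mathbf 1_{|x|\le n}\,u_0+n^{-1}\la x\ra^{-4}.
$$
The $u_n$ satisfy \eqref{eqn:universal}. By Proposition~\ref{prop:local} they are also uniformly bounded for small times, hence for all times. By \eqref{eqn:loglip}, $a[u_n(t)]\approx a[u_{0,n}]$ on bounded time intervals. In particular $m[u_n(t)]$ is bounded, and for large $n$ the coefficients $a[u_n]$ are locally bounded above and below. By the interior estimates, a subsequence converges in $C^{1,2}_{\rm loc}((0,\infty)\times\threed)$ to a function $u$. By (ii), $u$ takes the initial value $u_0$.

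It remains to check that the potentials converge. Use \eqref{eqn:test} with $\phi_R=\la x\ra^{-1}(1-\vartheta(|x|/R))$, where $\vartheta$ is the cutoff from Section~\ref{sec:fisher}. By \eqref{eqn:grad} and \eqref{eqn:growth},
$$
a[u_n]\,|\triangle\phi_R|+|\nabla a[u_n]|\,|\nabla\phi_R|\lesssim R^{-2/3}\la x\ra^{-1}.
$$
Gronwall's inequality then gives
$$
\int\phi_R\,u_n(t)\lesssim\int\phi_R\,\big(u_0+\la x\ra^{-4}\big)+R^{-2/3}.
$$
The right side is independent of $n$ and tends to $0$ as $R\to\infty$. Hence $a[u_n(t)]\to a[u(t)]$ pointwise. So $u$ is a global solution, and it inherits \eqref{eqn:universal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Mass}]
Here constants may depend on $u$. Let $a=a[u]$ and $\phi=\la x/R\ra^{-4}$ with $R\ge1$. On bounded time intervals,
$$
a|\triangle\phi|+|\nabla a||\nabla\phi|\lesssim R^{-2/3}\phi .
$$
By \eqref{eqn:test} and Gronwall's inequality, $\int\phi u(t)$ is bounded independently of $R$. Letting $R\to\infty$, we see that the mass is finite and that \eqref{eqn:mass} holds. For $\alpha\le1$ the mass does not increase, and the $L^q$ bound follows from \eqref{eqn:universal} by interpolation.

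Let $\alpha>1$. The mass increases; suppose that it stays bounded. Then \eqref{eqn:universal} and \eqref{eqn:grad} give
$$
a\lesssim\|u\|_{L^1}^{2/3}\|u\|_{L^\infty}^{1/3}\lesssim t^{-1/3},\qquad|\nabla a|\lesssim t^{-2/3}
$$
for all $t>0$. Take $\phi=\vartheta(|x|/R)$ in \eqref{eqn:test}. We obtain
$$
\int\phi\,u(t)\ge\int\phi\,u_0-C\big(t^{2/3}R^{-2}+t^{1/3}R^{-1}\big).
$$
If $t\ge1$ and $R=Lt^{1/3}$ with $L$ a large constant, the right side is at least $\frac12\int u_0$. By Cauchy--Schwarz, $\int u(t)^2\gtrsim1/t$ for $t\ge1$. By \eqref{eqn:mass} the mass is then unbounded, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJ} D. Bowman and S. Ji, \emph{Global existence for an isotropic Landau model}, arXiv:2403.10810.

\bibitem{Chen} J. Chen, \emph{Nearly self-similar blowup of the slightly perturbed homogeneous Landau equation with very soft potentials}, arXiv:2311.11511.

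\bibitem{DGGL} L. Desvillettes, W. Golding, M. P. Gualdani and A. Loher, \emph{Production of the Fisher information for the Landau--Coulomb equation with $L^1$ initial data}, arXiv:2410.10765.

\bibitem{GGN} N. Gismondi, W. Golding and M. Novack, \emph{A sharp rigidity/flexibility threshold for the isotropic Landau equation}, arXiv:2608.13758.

\bibitem{GKS} P. T. Gressman, J. Krieger and R. M. Strain, \emph{A non-local inequality and global existence}, Adv. Math. \textbf{230} (2012); arXiv:1202.4088.

\bibitem{GG} M. Gualdani and N. Guillen, \emph{Estimates for radial solutions of the homogeneous Landau equation with Coulomb potential}, Anal. PDE \textbf{9} (2016); arXiv:1412.0146.

\bibitem{GZ} M. Gualdani and N. Zamponi, \emph{Global existence of weak even solutions for an isotropic Landau equation with Coulomb potential}, arXiv:1708.02095.

\bibitem{GS} N. Guillen and L. Silvestre, \emph{The Landau equation does not blow up}, arXiv:2311.09420.

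\bibitem{Helein} F. H\'elein, \emph{In\'egalit\'e isop\'erim\'etrique et calibration}, Ann. Inst. Fourier \textbf{44} (1994), 1211--1218.

\bibitem{Ji} S. Ji, \emph{Bounds for the optimal constant of the Bakry--\'Emery $\Gamma_2$ criterion inequality on $\mathbb{RP}^{d-1}$}, arXiv:2408.13954.

\bibitem{Ji2} S. Ji, \emph{Dissipation estimates of the Fisher information for the Landau equation}, arXiv:2410.09035.

\bibitem{KS} J. Krieger and R. M. Strain, \emph{Global solutions to a non-local diffusion equation with quadratic non-linearity}, Comm. Partial Differential Equations \textbf{37} (2012); arXiv:1012.2890.

\bibitem{Lieberman} G. M. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.

\end{thebibliography}

\end{document}
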